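# Identity testing with the sharp constant for every null distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in polynomial time, a test of identity to a known distribution $P$ that uses $1+o(1)$ times the minimum possible number of samples as the error probability tends to zero. The $o(1)$ is uniform over all $P$, all alphabet sizes, and all total variation distances bounded away from 1. We also prove that the Chernoff bound of Dang, McKelvie, Valiant and Wang is tight in the exponent, uniformly over all instances of their Poisson model. Their lower bound applies only in the limit where a fixed instance is subdivided infinitely often.

## 1. Introduction

Let $P$ be a known distribution on a finite set. Call $Q$ *$\tau$-far* if $\frac12\|P-Q\|_1\ge\tau$. We always assume that such a $Q$ exists. The *risk* of a test is the larger of its probability of rejecting $P$ and its worst-case probability of accepting a $\tau$-far $Q$.

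Let $R^*(k)=R^*(P,k,\tau)$ be the smallest risk achievable with $k$ independent samples, and let $k^*(\delta)=\min\{k:R^*(k)\le\delta\}$. A test is *semilinear* if it thresholds $\sum_jF_j(N_j)$, where $N_j$ counts symbol $j$.

### Previous results

Hoeffding [5] found the optimal error exponent for fixed $P$ and $\tau$. Valiant and Valiant [10] bounded $k^*(1/3)$ for each $P$, losing constant factors in both the sample size and the distance. Diakonikolas, Gouleakis, Peebles and Price [2] determined the worst case of $k^*(\delta)$ over $P$ up to a constant factor.

For the uniform distribution on $n$ symbols, sharp constants are known in several regimes. Huang and Meyn [6] treat $k\ll n$. Gupta and Price [4] treat $k\ll n/\tau^2$ and $k\gg n/\tau^2$ with small $\tau$, and leave $k\asymp n/\tau^2$ open. Kipnis [7] treats constant risk.

For general $P$, the strongest sharp result we know is that of Dang, McKelvie, Valiant and Wang [1]. In their model one observes independent counts $N_j\sim\mathrm{Poi}(\mu_j)$ on the support of $P$. The null is $\mu=\lambda:=kP$. The alternatives are all nonnegative vectors with $\|\mu-\lambda\|_1\ge k\varepsilon$, of any total mass. Write $R^{\rm Poi}(P,k,\varepsilon)$ for the minimax risk. Their optimized Chernoff bound is

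$$\Delta=\inf_F\max\Big\{\inf_{u\ge0}\sum_j\log \mathbb E_{\mathrm{Poi}(\lambda_j)}e^{uF_j},\ \sup_{(\xi_j)}\inf_{u\le0}\sum_j\int\log \mathbb E_{\mathrm{Poi}(\mu)}e^{uF_j}\,\xi_j(d\mu)\Big\}.\tag{1}$$

Here symbols of equal mass share a table, and the $\xi_j$ are probability measures with $\sum_j\int|\mu-\lambda_j|\,\xi_j(d\mu)\ge k\varepsilon$.

Let $P^{(s)}$ be $P$ with each symbol split into $s$ equal parts. The main theorem of [1] gives an efficient semilinear test with risk at most $e^\Delta$. It also shows that $\frac1s\log R^{\rm Poi}(P^{(s)},sk,\varepsilon)\to\Delta$ for fixed $P,k,\varepsilon$.

This leaves two gaps. First, the lower bound says nothing about any given instance, or about any other sequence of instances.

Second, $\Delta$ is not the right exponent for testing probability distributions. Take $P=(p,1-p)$ and $\tau=\varepsilon/2\le p\le\frac12$. The alternative $(1+\varepsilon)\lambda$ forces $-\Delta\le2k\tau^2$, whereas the binomial test gives $R^*(k)\le2e^{-k\tau^2/(16p)}$. The exponents differ by an unbounded factor as $p\to0$. A fixed-sample version is outlined in [1, §1.2.4] but not proved.

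### New results

**Theorem 1.** Fix $\gamma,\tau_0\in(0,1)$. There are constants $C,\delta_0>0$, depending only on $\gamma$ and $\tau_0$, such that the following holds for every $P$ and every $0<\tau\le\tau_0$.

* **(a)** For every $k$ there is a $k$-sample test with risk at most $C\,R^*(k)^{1-\gamma}$. It discards a random number of samples, at most $\sqrt k$, and then takes the OR of at most $C$ semilinear tests.
* **(b)** For every $\delta\le\delta_0$, a test of this form has risk at most $\delta$ and uses at most $(1+\gamma)k^*(\delta)$ samples.

For rational input, these tests can be constructed in time polynomial in the input length and their sample size.

The comparison is with all tests, at the same $P$ and the same $\tau$.

**Theorem 2.** For every $\gamma\in(0,1)$ there is $C$ such that, for all $P$, $k$ and $\varepsilon>0$,
$$C^{-1}e^{(1+\gamma)\Delta}\le R^{\rm Poi}(P,k,\varepsilon)\le e^{\Delta}.$$

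The upper bound is from [1]. The new lower bound shows that their test has the optimal exponent in their model along every sequence of instances with $\Delta\to-\infty$.

We also obtain a fixed-sample counterpart of their limit theorem.

**Corollary 3.** Fix $P$, $k$ and $\tau<1$. Then $-\frac1s\log R^*(P^{(s)},sk,\tau)$ converges to the value of the convex program (3) below with $m=\eta=0$. This exponent is attained by tests as in Theorem 1 with a single semilinear component.

The constants are large and we have not optimized them. Theorem 1 does not cover $\tau\to1$, and it does not give the sharp sample size at a fixed $\delta$.

### Method

The link between Chernoff-optimal tables and hard alternatives comes from [1]. We express the exponent as a convex program and take a point on its *central path*, the minimizer of the logarithmic barrier from interior-point methods [8]. At this point each constraint's slack, multiplied by its Lagrange multiplier, equals the same number $t$.

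The main work is to show that the corresponding random quantities have variance much smaller than $t^2$, with no dependence on the alphabet. The classical change-of-measure argument then gives the lower bound. The few heaviest symbols are handled by enumeration, as in approximation schemes for knapsack [9].

## 2. A convex program

Fix $\eta\in(0,1/100]$. An integer $m\ge1$ and a number $t_0$ are chosen in Lemma 7. Constants implicit in $\lesssim,\asymp$, and those called $C_1,C_2,\dots$, depend only on $\eta,\tau_0$, and not on $m,t_0$. A plain $C$ may also depend on $m,t_0$.

Let $p_1\ge\dots\ge p_n>0$ be the nonzero masses of $P$. Put $\lambda_j=kp_j$ and $\rho=k\tau$. Write $\mathrm{Poi}_\mu(i)$ for the Poisson mass function, and
$$h(u)=e^u-1-u,\qquad d(x\|y)=x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2.$$

For a law $\pi$ of a pair $(\mu,N)\in[0,\infty)\times\mathbb Z_{\ge0}$, let $M$ be the law of $N$. Given $\lambda>0$, define
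$$L_0=\log\frac{M(N)}{\mathrm{Poi}_\lambda(N)},\qquad L_1=\log\frac{M(N\mid\mu)}{\mathrm{Poi}_\mu(N)},\qquad I_i(\pi)=\mathbb EL_i .$$
Both $I_i$ are relative entropies and are convex in $\pi$. We consider only laws for which they are finite.

A law $M$ with mean $x$ satisfies $\mathrm{KL}(M\|\mathrm{Poi}_y)=\mathrm{KL}(M\|\mathrm{Poi}_x)+d(x\|y)$. With the joint convexity of $d$, this gives
$$|\sqrt{\mathbb EN}-\sqrt\lambda|\le\sqrt{I_0},\qquad|\sqrt{\mathbb E\mu}-\sqrt{\mathbb EN}|\le\sqrt{I_1}.\tag{2}$$

A *pattern* $\sigma$ assigns a sign to each coordinate $j\le\min(m,n)$. These coordinates are *forced* and the others are *free*. Define
$$(U_j^+,U_j^-)(\mu)=\begin{cases}(\mu-\lambda_j,\ 0)&\sigma_j=+,\\(0,\ \lambda_j-\mu)&\sigma_j=-,\\((\mu-\lambda_j)_+,\ (\lambda_j-\mu)_+)&j\text{ free.}\end{cases}$$
Let $\mathcal A_\sigma$ be the set of coordinates not forced to $+$. Call $\sigma$ *admissible* if $P(\mathcal A_\sigma)>\tau$.

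A *design* consists of laws $\pi_1,\dots,\pi_n$ and a number $\varphi\ge0$, which represents intensity placed outside the support of $P$. Its costs and slacks are
$$\mathcal I_0=\sum_jI_0(\pi_j),\qquad\mathcal I_1=\sum_jI_1(\pi_j)+(1-\eta)\varphi,$$
$$X_+=\sum_j\mathbb EU_j^++\varphi-\rho,\qquad X_-=\sum_j\mathbb EU_j^--\rho,\qquad X_N=\sum_j\mathbb EN_j-k.$$
Set
$$V_\sigma=\inf\{\max(\mathcal I_0,\mathcal I_1):X_+,X_-,X_N\ge0\},\qquad V(k)=\min_{\sigma\text{ admissible}}V_\sigma.\tag{3}$$

The all-minus pattern with $\mu_j=(1-\tau)\lambda_j$, $N_j\sim\mathrm{Poi}(\lambda_j)$ and $\varphi=\rho$ shows that
$$V(k)\le k\log\frac1{1-\tau}.\tag{4}$$

**A strictly feasible design.** Let $\sigma$ be admissible. Take $\mu_j=\lambda_j$ outside $\mathcal A_\sigma$. Inside $\mathcal A_\sigma$, scale $\lambda$ down so that $X_-=k(P(\mathcal A_\sigma)-\tau)/2$. Then $\sum_j\mu_j\ge k(1-\tau)/2$. Take $\varphi=2\rho$ and $N_j\sim\mathrm{Poi}(2k\mu_j/\sum_i\mu_i)$. This design has
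$$\mathcal I_0,\mathcal I_1\lesssim k,\qquad X_+=\rho,\qquad X_-=k(P(\mathcal A_\sigma)-\tau)/2,\qquad X_N=k.\tag{5}$$

**Lemma 4 (central point).** Let $\sigma$ be admissible and $t>0$. There are a design, a number $D$, and positive weights $\theta_0,\theta_1,a_+,a_-,z$ such that $\theta_0+\theta_1=1$, $a_+\le(1-\eta)\theta_1$, and
$$\theta_0(D-\mathcal I_0)=\theta_1(D-\mathcal I_1)=a_+X_+=a_-X_-=zX_N=t.\tag{6}$$
Each $\pi_j$ minimizes
$$J_j(\pi)=\theta_0I_0+\theta_1I_1-\mathbb E[z(N-\lambda_j)+a_+U_j^++a_-U_j^-].$$
Writing $-G_j$ for this minimum,
$$D-5t=(a_++a_-)\rho-\sum_jG_j=\min_{\rm designs}\big[\theta_0\mathcal I_0+\theta_1\mathcal I_1-a_+X_+-a_-X_--zX_N\big].\tag{7}$$
In particular, $V_\sigma\le D\le V_\sigma+5t$.

*Proof.* Minimize
$$D-t\log\big[(D-\mathcal I_0)(D-\mathcal I_1)X_+X_-X_N\big]$$
over designs and $D$ for which all five factors are positive. By (5) this domain is nonempty.

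We first show that the minimum is attained. By (2), each factor is $\lesssim k+D$. Along a minimizing sequence, therefore, $D$, $\varphi$ and all means are bounded, and the factors stay away from zero. Pass to a subsequence on which these numbers and all $I_i(\pi_j)$ converge, and the laws converge weakly.

Bounded $I_0$ makes $N_j$ uniformly integrable, so its mean passes to the limit. The mean of $\mu_j$ may drop, say by $\ell_j\ge0$. We add $\sum_j\ell_j$ to $\varphi$, so that neither $X_+$ nor $X_-$ drops. Both $I_0$ and
$$I_1-(1-\eta)\mathbb E\mu=\mathbb E\,\mathrm{KL}\big(M(\cdot\mid\mu)\,\|\,\mathrm{Poi}_{\eta\mu}\big)+(\log\eta)\,\mathbb EN$$
are lower semicontinuous along the sequence. Hence neither cost increases, and the limiting design is a minimizer.

Define the weights by (6). The five factors are concave in the pair (design, $D$). Take a small step from the minimizer toward any other pair, bound the factors below by linear interpolation, and differentiate. This shows that the minimizer also minimizes
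$$D-\theta_0(D-\mathcal I_0)-\theta_1(D-\mathcal I_1)-a_+X_+-a_-X_--zX_N$$
over all designs and all real $D$. The minimum value is $D-5t$. Minimizing separately over $D$, $\varphi$ and each $\pi_j$ gives the remaining assertions. ∎

Until further notice assume $k\ge t_0$, and take $t=\max(\eta V_\sigma,t_0)$. Then $D\le(1/\eta+5)t$, and $t\lesssim k$ by (5). Use $\theta_i\ge t/D$, and insert the design (5) into (7), to get
$$\theta_0,\theta_1\ge\eta/2,\qquad z\lesssim1,\qquad a_-\lesssim\frac1{P(\mathcal A_\sigma)-\tau}.\tag{8}$$
The bound on $a_-$ is used only for the running time.

## 3. Concentration at the central point

Fix one coordinate and drop its index. In §§3.1–3.2 we use only that $\pi$ minimizes $J$, with value $-G$, and that
$$\theta_0+\theta_1=1,\quad\theta_i\ge\eta/2,\quad0\le z\lesssim1,\quad0<a_+\le(1-\eta)\theta_1,\quad a_->0.$$

### 3.1 Optimality conditions

For a sign $s=\pm1$, define $x_s,y_s$ by
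$$e^{y_s}=1-sa_s/\theta_1,\qquad\theta_0x_s+\theta_1y_s=z.$$
Both $x_s$ and $-y_s$ are bounded above by a constant. Put
$$g_s=\theta_0h(x_s)+\theta_1h(y_s),\qquad A_s=e^{x_s}h(-x_s),\qquad B_s=e^{x_s}h(-y_s),$$
$$\omega_s=z+|x_s|,\qquad r_s=\min(1,z+a_s),\qquad r=\max_sr_s,\qquad g=\max_sg_s.$$
None of these depends on the coordinate. They satisfy
$$\begin{gathered}A_s+B_s\asymp\min(1,g_s)\asymp r_s^2,\qquad e^{x_s}h(\omega_s)\lesssim r_s^2,\qquad r_s+|y_s|\lesssim\omega_s,\\ z+|e^{x_s}-1|+|e^{-y_s}-1|+|e^{x_s-y_s}-1|\lesssim r_s.\end{gathered}\tag{9}$$

To check (9), note that $|x_s|+|y_s|\asymp\omega_s\asymp z+|y_s|$. If $r_s<1$, these quantities are $\asymp r_s$, and (9) follows from Taylor's theorem. If $r_s=1$, they are $\gtrsim1$. The upper bounds then follow from the boundedness of $(1+|x_s|)e^{x_s}$ and $e^{-y_s}$. For $A_s+B_s\gtrsim1$, use $A_s\gtrsim1$ when $x_s\le-1$, and $e^{x_s}\gtrsim1$ otherwise.

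A forced coordinate has one *allowed* sign, which we call $S$. For a free coordinate both signs are allowed, and we set $S=+$ if $\mu\ge\lambda$ and $S=-$ otherwise. In both cases
$$a_+U^++a_-U^-=Sa_S(\mu-\lambda)\ge sa_s(\mu-\lambda)\quad\text{for every allowed }s.$$
Put $\kappa_s=\lambda e^{x_s}\lesssim\lambda$, $\kappa=\kappa_S$ and $\nu=\mu e^{y_S}$.

**Lemma 5.** The function $f=\log(M/\mathrm{Poi}_\lambda)$ is finite everywhere. For every $\mu\ge0$,
$$\theta_1\log\mathbb E_{\mathrm{Poi}(\mu)}e^{(z(N-\lambda)-\theta_0f(N))/\theta_1}+a_+U^+(\mu)+a_-U^-(\mu)\le G.\tag{10}$$
Almost surely under $\pi$,
$$Y:=\theta_0L_0+\theta_1L_1=z(N-\lambda)+a_+U^++a_-U^--G,\tag{11}$$
$$\mathbb E[N\mid\mu]=\nu.\tag{12}$$
Finally, $\Gamma_s:=G-\lambda g_s\ge0$ for every allowed $s$.

*Proof.* Suppose $M(i)=0$. Mixing in the point mass at $(\lambda,i)$ with small weight $u$ changes $J$ by at most $\theta_0u\log u+O(u)<0$. So $f$ is finite.

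Let $\pi'$ have deterministic $\mu$ and finitely supported $N$. Differentiate $I_0$ along the segment from $\pi$ to $\pi'$, and use the convexity of $I_1$. This gives
$$\theta_0\mathbb E'f(N)+\theta_1I_1(\pi')-\mathbb E'[z(N-\lambda)+a_+U^++a_-U^-]\ge-G.$$
Choose the law of $N$ proportional to $\mathrm{Poi}_\mu(i)e^{(zi-\theta_0f(i))/\theta_1}$ on $\{0,\dots,\ell\}$, and let $\ell\to\infty$. This proves (10).

By (10), the kernel
$$\widetilde M(i\mid\mu)=\mathrm{Poi}_\mu(i)\exp\big\{[z(i-\lambda)-\theta_0f(i)+a_+U^++a_-U^--G]/\theta_1\big\}$$
has mass at most 1. Also $0=J(\pi)+G=\theta_1\mathbb E\,\mathrm{KL}(M(\cdot\mid\mu)\|\widetilde M(\cdot\mid\mu))$. The two kernels therefore agree almost surely, which is (11).

Next replace $\mu$ by $e^{-y_S}\mathbb E[N\mid\mu]$, leaving $N$ unchanged. Bound the new $I_1$ by data processing, and bound the new reward below using the old sign $S$. The change in $J$ is at most $-\theta_1\mathbb E\,d(\mathbb E[N\mid\mu]\,\|\,\nu)$. This forces (12).

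Finally, the law with $\mu=\kappa_se^{-y_s}$ and $N\sim\mathrm{Poi}(\kappa_s)$ has $I_0=\lambda A_s$ and $I_1=\lambda B_s$. Substitution gives $J\le-\lambda g_s$. ∎

### 3.2 The variance of one coordinate

Let $c=I_0+I_1$. Let $v$ be the sum of the variances of $L_0$, $L_1$, $zN$, $a_+U^+$ and $a_-U^-$. By (11), any one of these variances is $\lesssim$ the sum of the other four.

**Lemma 6.**

1. If the coordinate is forced to sign $s$, then $c\asymp\lambda r_s^2$ and $v\lesssim c$.
2. If it is free, then $\lambda r^2\lesssim1+c$ and $v\lesssim(1+\lambda r^2)^2$. If moreover $\min_sg_s\le g/2$, then $v\lesssim1+c$.
3. If it is free and $c\le1$, then $\lambda z^2\lesssim c$ and $v\lesssim c$.

*Proof.* Define
$$W_0^s=\log\frac{M(N)}{\mathrm{Poi}_{\kappa_s}(N)},\qquad W_1^s=\log\frac{M(N\mid\mu)}{\mathrm{Poi}_{\mu e^{y_s}}(N)}.$$
Then $\mathbb Ee^{-W_i^s}\le1$, and (11) becomes
$$\theta_0W_0^S+\theta_1W_1^S=-\Gamma_S\le0.\tag{13}$$

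**Part 1.** Here $S=s$ is constant, so both $\mathbb EW_i^s$ are relative entropies. By (13), both vanish. Thus $N\sim\mathrm{Poi}(\kappa_s)$, and $N$ given $\mu$ is $\mathrm{Poi}(\nu)$. Comparing variances gives $\nu=\kappa_s$ almost surely. Hence $c=\lambda(A_s+B_s)$ and $v=(x_s^2+y_s^2+z^2)\kappa_s$. Apply (9) and $\omega_s^2\le2h(\omega_s)$.

**Part 2.** For any set $\mathcal B$ of integers, (13) and Hölder's inequality give
$$\Pr(S=s,\,N\in\mathcal B)=e^{-\Gamma_s}\mathbb E[e^{-\theta_0W_0^s-\theta_1W_1^s};\,S=s,N\in\mathcal B]\le e^{-\Gamma_s}\mathrm{Poi}_{\kappa_s}(\mathcal B)^{\theta_0}.$$
The Poisson Chernoff bound is $\mathrm{Poi}_{\kappa_s}\{i:d(i\|\kappa_s)\ge u\}\le2e^{-u}$. Therefore
$$\Pr(d(N\|\kappa)\ge u)\le4e^{-\theta_0u},\qquad\Pr(\Gamma_S\ge u)\le2e^{-u}.\tag{14}$$
Also $\Pr(W_i^S\le-u)\le2e^{-u}$. By (13), the positive part of each $W_i^S$ is at most $2/\eta$ times the negative part of the other. Consequently
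$$H:=1+\Gamma_S+|W_0^S|+|W_1^S|+d(N\|\kappa)\quad\text{satisfies}\quad\|H\|_2\lesssim1.$$

Put $b=\sqrt{1+\lambda r^2}$. Apply $d(N\|\kappa)\ge u(N-\kappa)-\kappa h(u)$ with $u=\pm\omega_S/b$. Since $\kappa h(u)\le\kappa h(\omega_S)/b^2\lesssim1$, we get $\omega_S|N-\kappa|\lesssim bH$. By (12) and conditional Jensen,
$$\|\omega_S(\nu-\kappa)\|_2\le\|\omega_S(N-\kappa)\|_2\lesssim b.$$

We have the exact expansions
$$\begin{aligned}L_0&=\lambda A_S+W_0^S+x_S(N-\kappa),\\L_1&=\lambda B_S+W_1^S+y_S(N-\kappa)+(e^{-y_S}-1)(\nu-\kappa),\\z(N-\lambda)&=z\lambda(e^{x_S}-1)+z(N-\kappa),\\a_+U^+&=\mathbf 1_{S=+}\,a_+\big[\lambda(e^{x_+-y_+}-1)+e^{-y_+}(\nu-\kappa)\big].\end{aligned}\tag{15}$$
By (9) and $a_+\le r_+$, each left side equals $T_S$ plus an error of $L^2$ norm $\lesssim b$, for some deterministic $T_\pm$ with $|T_s|\lesssim\lambda r_s^2$. Hence $v\lesssim b^4$.

The first two expansions also give $\mathbb E\lambda r_S^2\lesssim c+b$. Since $\lambda(g-g_S)\le\Gamma_S$, (9) gives $\lambda r^2\lesssim\lambda r_S^2+\Gamma_S$. So $\lambda r^2\lesssim c+b$, which implies $\lambda r^2\lesssim1+c$.

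If $g_s\le g/2$, then $\Gamma_s\ge\lambda g/2\gtrsim\lambda r^2$. Thus $|T_S-T_{-s}|\lesssim H$, and $v\lesssim b^2\lesssim1+c$.

**Part 3.** Now $c\le1$, so $\lambda r^2\lesssim1$ by Part 2. Each $Z\in\{L_0,L_1,Y\}$ has $\mathbb Ee^{-Z}\le1$ and $\mathbb EZ\le c$, so $\mathbb Eh(-Z)\le c$. Writing $Z_-$ for the negative part, we get
$$\mathbb EZ_-^2+\mathbb E\min(1,Z^2)\lesssim c.\tag{16}$$

*Step A: $\lambda z^2\lesssim c$.* Squared Hellinger distance is at most relative entropy. So for $0\le\psi\le1$ and two laws at relative entropy $I$, the mean of $\psi$ under either law is at most twice its mean under the other, plus $2I$. We call this a *transfer*.

Choose $\zeta\asymp z$ with $0\le\zeta\le1$, and put $q=2(1-\cos\zeta)<1$. Let $N'$ be a conditionally independent copy of $N$ given $\mu$, with corresponding value $Y'$. By (11), $Y-Y'=z(N-N')$. So (16) gives $\mathbb E[1-\cos\zeta(N-N')]\lesssim c$.

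Transfer to the law under which $N,N'$ are conditionally independent $\mathrm{Poi}(\mu)$ variables. This gives $\mathbb E[1-e^{-q\mu}]\lesssim c$. Now $1-e^{-q\mu}$ is the $\mathrm{Poi}(\mu)$ mean of $\psi(N)=1-(1-q)^N$. Transfer $\psi$ to $\pi$ and then to $\mathrm{Poi}(\lambda)$, to get $1-e^{-q\lambda}\lesssim c$. Since $q\lambda\asymp\lambda z^2\lesssim1$, the claim follows.

*Step B: tails.* Suppose $0<w\le1$ and $\lambda w^2\lesssim1$. We claim that, for a large constant $C_1$,
$$\mathbb E(w|\nu-\kappa|-C_1)_+^2\le\mathbb E(w|N-\kappa|-C_1)_+^2\lesssim(\lambda w^2)^2.\tag{17}$$
The first inequality is Jensen's. For the second, use $d(N\|\kappa)\ge\frac12|N-\kappa|\log(1+|N-\kappa|/\kappa)$ and $\kappa\le C_2\lambda$. If $Z=w|N-\kappa|\ge1$, Bernoulli's inequality gives
$$d(N\|\kappa)\ge\frac Z{2w}\log\Big(1+\frac1{w\kappa}\Big)\ge\frac{Z\ell}2,\qquad\text{where }\ell=\log\Big(1+\frac1{C_2\lambda w^2}\Big)\gtrsim1.$$
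By (14), $\Pr(Z\ge u)\le4e^{-\theta_0u\ell/2}$ for $u\ge1$. Integrating from $C_1=8/\eta$ gives a bound $\lesssim e^{-2\ell}$, which proves (17).

If $\lambda\ge1$, apply (17) with $w=\lambda^{-1/2}$. If $\lambda<1$, apply it with $w=1$, and note that $\mathbb E|N-\kappa|\lesssim\lambda+c$ by (2). In both cases $\mathbb E(\nu-\kappa)^2\le\mathbb E(N-\kappa)^2\lesssim\lambda+c$. By (9), both $|\kappa-\lambda|$ and $|\kappa e^{-y_S}-\lambda|$ are $\lesssim\lambda r\lesssim\sqrt\lambda$. Hence
$$\mathbb E(N-\lambda)^2+\mathbb E(\mu-\lambda)^2\lesssim\lambda+c.\tag{18}$$
With Step A, this gives $\mathbb E[z^2(N-\lambda)^2]\lesssim c$.

*Step C: the weights.* We show that there is a sign $s$ with
$$\mathbb E[a_s^2(\mu-\lambda)^2]\lesssim c,\tag{19}$$
and that
$$\lambda w^2\lesssim\sqrt c,\qquad\text{where either }w=r,\text{ or }w=r_+\text{ and }\lambda\le1.\tag{20}$$
Both claims are immediate, with $s=+$ and $w=r$, whenever $\lambda\lesssim c$. So assume $\lambda>32c$. Then (2) gives $\mathbb E\mu\ge\lambda/2$, and we can choose $s$ with $\mathbb E[\mu;S=s]\ge\lambda/4$. By (12),
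$$c\ge\mathbb E\,d(\nu\|\mu)\ge\tfrac\lambda4\,d(e^{y_s}\|1)\gtrsim\lambda\min(1,a_s^2).$$
If $a_s>1$, then $\lambda\lesssim c$ and we are done. Otherwise $\lambda a_s^2\lesssim c$, and (18) gives (19).

If $s=+$ and $\lambda\le1$, Step A gives (20) with $w=r_+$. In the remaining cases $\Pr(S=s)\gtrsim1$. For $s=-$, this holds because $\mu<\lambda$ on that event. For $\lambda>1$, it follows from Cauchy–Schwarz and $\mathbb E\mu^2\lesssim\lambda^2$. By (11),
$$0\le G\,\mathbf 1_{S=s}\le z|N-\lambda|+a_s|\mu-\lambda|+Y_-.$$
Taking $L^2$ norms gives $\lambda r^2\lesssim\lambda g\le G\lesssim\sqrt c$. This is (20) with $w=r$.

*Step D: conclusion.* By (13) and (15),
$$Y\le\lambda(A_S+B_S)+z(N-\kappa)+\theta_1(e^{-y_S}-1)(\nu-\kappa).$$
Hence $Y\le C_3(1+w|N-\kappa|+w|\nu-\kappa|)$ with the $w$ of (20). For $w=r$ this follows from (9). For $w=r_+$ and $\lambda\le1$, note also that on $S=-$ the last term of the display is at most $\kappa\lesssim1$.

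Now (16), (17) and (20) give $\mathbb EY^2\lesssim c+(\lambda w^2)^2\lesssim c$. Since $\theta_i(L_i)_+\le Y_++(L_{1-i})_-$, we also get $\mathbb EL_i^2\lesssim c$. Step B bounds the variance of $zN$, and (19) bounds that of $a_sU^s$. These are four of the five variances, so $v\lesssim c$. ∎

### 3.3 Summing over coordinates

**Lemma 7.** One can choose $m$ and $t_0$, depending only on $\eta$ and $\tau_0$, so that
$$\sum_jv_j\le t^2/4,\qquad z\sqrt k\le t.$$

*Proof.* We have $\sum_jc_j\le2D\lesssim t$. Lemma 6 gives $\lambda_jz^2\lesssim c_j$ in every case, so $z^2k\lesssim t$.

Lemma 6 also gives $v_j\lesssim c_j$, unless $j$ is free, $c_j>1$ and $\min_sg_s>g/2$. In that case $r_+\asymp r_-\asymp r$. Since $\lambda_j\le\lambda_m$,
$$m\lambda_jr^2\le\sum_{i\le m}\lambda_ir^2\lesssim\sum_{i\le m}(1+c_i)\lesssim m+t.$$
Hence $v_j\lesssim(1+\lambda_jr^2)^2\lesssim c_j(1+t/m)$. Summing gives $\sum_jv_j\lesssim t+t^2/m$. Take $m$ and $t_0$ large. ∎

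## 4. The lower bound

From now on $k$ is arbitrary.

**Proposition 8.** $R^*(k)\ge C^{-1}e^{-(1+7\eta)V(k)}$.

*Proof.* Some $Q$ is at distance exactly $\tau$ from $P$. The laws $P^{\otimes k}$ and $Q^{\otimes k}$ overlap in mass at least $(1-\tau)^k$, so
$$R^*(k)\ge\tfrac12(1-\tau)^k.\tag{21}$$
This settles the case $k<t_0$.

Add a symbol $0$ of null mass zero. Extend an optimal test by rejecting whenever $0$ appears. We claim that its risk on the enlarged alphabet is at most $2R^*(k)$. Let $Q$ be $\tau$-far. If $Q_j\ge P_j$ for some original symbol $j$, move the mass $Q_0$ to $j$. This preserves the distance and cannot decrease the acceptance probability. If there is no such $j$, then $Q_0\ge\tau$, and the claim follows from (21).

Take the central point of a pattern with $V_\sigma=V(k)$, and draw $(\mu_j,N_j)\sim\pi_j$ independently. Let $\mathcal E$ be the event that
$$\sum_jU_j^++\varphi\ge\rho,\quad\sum_jU_j^-\ge\rho,\quad\sum_jN_j\ge k,\quad\sum_jL_{0,j}\le D,\quad\sum_jL_{1,j}\le D-(1-\eta)\varphi.$$
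By (6), Lemma 7 and Chebyshev's inequality, $\Pr(\mathcal E)\ge1/2$.

On $\mathcal E$, normalize $(\varphi,\mu_1,\dots,\mu_n)$ to a distribution $Q$. This $Q$ is $\tau$-far. Indeed, if the total mass is at least $k$, then $\sum_j(\lambda_j-kQ_j)_+\ge\sum_jU_j^-\ge\rho$. Otherwise $\sum_{j\ge0}(kQ_j-\lambda_j)_+\ge\varphi+\sum_jU_j^+\ge\rho$, where $\lambda_0=0$.

Given counts with total at least $k$, order the items at random and apply the test to the first $k$. If the counts are independent Poisson variables, these $k$ items are independent samples from the normalized intensity. On $\mathcal E$,
$$\prod_jM_j(N_j)\le e^D\prod_j\mathrm{Poi}_{\lambda_j}(N_j),\qquad\prod_jM_j(N_j\mid\mu_j)\le e^{D+\eta\varphi}\,\mathrm{Poi}_\varphi(0)\prod_j\mathrm{Poi}_{\mu_j}(N_j).$$
Use the first bound when the test rejects and the second when it accepts. Since $(1-\eta)\varphi\le D$,
$$\tfrac12\le2R^*(k)\,(e^D+e^{D+\eta\varphi})\le4R^*(k)\,e^{D/(1-\eta)}.$$
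Finally, $D\le(1+5\eta)V(k)+5t_0$. ∎

## 5. The test

**Proposition 9.** There is a test of the form in Theorem 1, together with a bound $\widehat R(k)$ on its risk, such that $\widehat R(k)\le Ce^{-(1-6\eta)V(k)}$. For rational input, both are computable in polynomial time.

*Proof.* Draw $K\sim\mathrm{Poi}(k)$ conditioned on $k-\sqrt k\le K\le k$, and use the first $K$ samples. By Stirling's formula, this range has probability bounded below by an absolute constant. So, up to a constant factor, it suffices to bound errors in the Poisson experiment restricted to this range.

We build one test for each pattern and reject if any of them rejects. There are at most $2^m$ patterns. Given a $\tau$-far $Q$, put $\mu_j=kQ_j$, and let $\varphi$ be $k$ times its mass outside the support of $P$. For the pattern $\sigma$ of the signs of $Q_j-P_j$,
$$\sum_jU_j^++\varphi\ge\rho,\qquad\sum_jU_j^-\ge\rho.\tag{22}$$

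In particular $P(\mathcal A_\sigma)\ge\tau$, so other patterns need no test. If $P(\mathcal A_\sigma)=\tau$, then $Q(\mathcal A_\sigma)=0$. For such a pattern, reject when no sample lies in $\mathcal A_\sigma$. This always rejects $Q$. By (4), it rejects $P$ with probability at most $(1-\tau)^{k-\sqrt k}\le Ce^{-(1-\eta)V(k)}$.

**Admissible patterns.** Take tables $F_j$ on $\{0,\dots,k\}$ and weights with $\theta_0+\theta_1=1$, $\theta_i\ge\eta/2$, $z,a_\pm\ge0$ and $a_+\le\theta_1$. Define
$$\begin{aligned}\alpha_j&=\theta_0\log\sum_{i\le k}\mathrm{Poi}_{\lambda_j}(i)e^{F_j(i)/\theta_0},\\\beta_j&=\max_{0\le\mu\le k}\Big[\theta_1\log\sum_{i\le k}\mathrm{Poi}_\mu(i)e^{(z(i-\lambda_j)-F_j(i))/\theta_1}+a_+U_j^+(\mu)+a_-U_j^-(\mu)\Big],\\\Psi&=(a_++a_-)\rho-z\sqrt k-\sum_j(\alpha_j+\beta_j).\end{aligned}$$
For a number $\Psi'\le\Psi$, reject if a symbol outside the support appears or if
$$\sum_jF_j(N_j)\ge T:=\sum_j\alpha_j+\theta_0\Psi'.$$

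Markov's inequality bounds the error under $P$ by $e^{-\Psi'}$. On acceptance, $T-\sum_jF_j(N_j)+z(\sum_jN_j-k+\sqrt k)\ge0$. So under (22), the acceptance probability is at most
$$e^{-\varphi}\exp\Big\{\frac{T+z\sqrt k+\sum_j\beta_j-a_+(\rho-\varphi)-a_-\rho}{\theta_1}\Big\}\le e^{(\theta_0\Psi'-\Psi)/\theta_1}\le e^{-\Psi'}.$$

For $k\ge t_0$, take the central weights and $F_j=\theta_0\max(f_j,-\log n)$. Then $\alpha_j\le1/n$, and $\beta_j\le G_j$ by (10). By (7) and Lemma 7,
$$\Psi\ge D-6t-1\ge(1-6\eta)V(k)-C.\tag{23}$$
For $k<t_0$, zero tables and $z=a_\pm=0$ give $\Psi\ge0$. By (4), the final bound in (23) again holds.

**Computation.** The function $\Psi$ is jointly concave in the tables and weights, because the perspective of log-sum-exp is convex.

Let "poly" denote a polynomial in $k$ and the input length. By (8) and $f_j(i)\le-\log\mathrm{Poi}_{\lambda_j}(i)$, the point used in (23) has $|F_j(i)|,z\le\mathrm{poly}$ and $a_-\le2^{\rm poly}$. Restrict the variables to these ranges.

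Replace the maximum in $\beta_j$ by a maximum over a grid. The grid consists of $0$ and a geometric sequence from $k$ down to $2^{-\rm poly}$, with consecutive ratio $1+1/(nk)$. It has polynomial size. Rounding $\mu$ down to the grid lowers the bracket by at most $O(1/n)$, for the following reasons:

* $U^-$ does not decrease, and $a_+U^+$ decreases by at most $1/n$.
* If the rounded value is positive, each $\mathrm{Poi}_\mu(i)$ with $i\le k$ decreases by a factor of at most $e^{1/n}$.
* If it is zero, the terms with $i\ge1$ contribute a relative amount at most $\mu2^{\rm poly}$. This is at most $1/n$ when the grid extends far enough.

We obtain a concave function within $O(1)$ of $\Psi$. It is $2^{\rm poly}$-Lipschitz on an explicit polytope, and can be evaluated to polynomially many bits in polynomial time. The ellipsoid method [3] maximizes such a function to additive error 1 in polynomial time. This gives tables and a certified $\Psi'$ satisfying the final bound in (23). Rounding $T$ to within $\eta$ costs a constant factor in the risk. Adding the certified bounds over all patterns gives $\widehat R(k)$. ∎

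## 6. Proofs of Theorem 1 and Corollary 3

Take $\eta=\gamma/100$. Theorem 1(a) follows from Propositions 8 and 9, since $(1-6\eta)/(1+7\eta)\ge1-\gamma$.

For (b), we first show that
$$V(k')\le(k'/k)\,V(k)\qquad\text{for }k'\le k.\tag{24}$$
Given a design at $k$, multiply each $\mu_j$ and $\varphi$ by $k'/k$, and keep each counted item independently with probability $k'/k$. The slacks scale by $k'/k$.

The relative entropies are multiplied by at most $k'/k$. This is the thinning inequality (see Yu [11]), and we recall its proof. Throw the items uniformly into $k$ boxes. Under the Poisson reference law, the box counts are independent and identically distributed. By exchangeability and convexity, the successive terms in the chain rule for relative entropy are nondecreasing. So the first $k'$ boxes carry at most a fraction $k'/k$ of the total. This proves (24).

Write $k^*=k^*(\delta)$. Proposition 8 gives $(1+7\eta)V(k^*)\ge\log(1/\delta)-C$. By (21), $k^*\to\infty$ uniformly as $\delta\to0$. So for small $\delta$, the integer $k=\lfloor(1+\gamma)k^*\rfloor$ is at least $(1+\gamma/2)k^*$. By (24) and Proposition 9,
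$$\widehat R(k)\le C\,\delta^{(1-6\eta)(1+\gamma/2)/(1+7\eta)}.$$
The exponent exceeds 1, so $\widehat R(k)\le\delta$ for $\delta\le\delta_0$. The algorithm tries $k=1,2,\dots$ until $\widehat R(k)\le\delta$. This proves Theorem 1. ∎

For Corollary 3, note that the $m$ largest masses of $P^{(s)}$ are equal once $s\ge m$. The proof of Lemma 7 then works with no forced coordinates, because $\lambda_j\le\lambda_m$ for every $j$. So Propositions 8 and 9 hold with the single empty pattern.

Let $V^\eta$ be the value of that program for $(P,k)$. Its value for $(P^{(s)},sk)$ is $sV^\eta$. One inequality follows by replicating a design. The other follows by averaging the laws of the $s$ copies and using convexity. Finally, $(1-\eta)V^0\le V^\eta\le V^0$. Let $s\to\infty$ and then $\eta\to0$. Letting $\eta$ decrease slowly with $s$ gives tests that attain the limit. ∎

## 7. Proof of Theorem 2

Take $\eta=\gamma/100$ and force the first $\min(m,n)$ coordinates to $+$. Replace the three constraints in (3) by the single constraint
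$$\sum_j\mathbb E(U_j^++U_j^-)+\varphi\ge k\varepsilon.$$
A large $\varphi$ makes it strictly feasible. Let $V$ be the value of this program, and put $t=\max(\eta V,t_0)$.

The proof of Lemma 4, now with three barrier terms, gives a central point with $z=0$, $a_+=a_-=a\le(1-\eta)\theta_1$, $\theta_i\ge\eta/2$, and
$$V\le D\le V+3t,\qquad D-3t=ak\varepsilon-\sum_jG_j.$$
Section 3 applies. Its constants now depend only on $\eta$, because $\tau_0$ was used only to bound $z$.

**Lower bound on the risk.** By Lemma 7 and Chebyshev's inequality, with probability at least $1/2$ we have
$$\sum_j(U_j^++U_j^-)+\varphi\ge k\varepsilon,\qquad\sum_jL_{0,j}\le D,\qquad\sum_jL_{1,j}\le D-(1-\eta)\varphi.$$
On this event, add $\varphi$ to $\mu_1$. Since coordinate 1 is forced to $+$, the resulting vector is an alternative. Also $\mathrm{Poi}_{\mu_1+\varphi}\ge e^{-\varphi}\mathrm{Poi}_{\mu_1}$. The change of measure in Section 4 therefore gives
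$$R^{\rm Poi}\ge\tfrac14e^{-D/(1-\eta)}\ge C^{-1}e^{-(1+7\eta)V}.\tag{25}$$

**Comparison with $\Delta$.** We claim that every coordinate has a table $f_j$ with $\mathbb E_{\mathrm{Poi}(\lambda_j)}e^{f_j}=1$ and
$$\theta_1\log\mathbb E_{\mathrm{Poi}(\mu)}e^{-\theta_0f_j/\theta_1}+a|\mu-\lambda_j|\le G_j'\quad\text{for all }\mu\ge0.\tag{26}$$
Here $G_j'=G_j$ for free coordinates and $G_j'=G_j+\log2$ for forced ones. For free coordinates this is (10).

For a forced coordinate, put $f^s=\log(\mathrm{Poi}_{\kappa_s}/\mathrm{Poi}_{\lambda_j})$. Direct calculation gives
$$\theta_1\log\mathbb E_{\mathrm{Poi}(\mu)}e^{-\theta_0f^s/\theta_1}+sa(\mu-\lambda_j)=\lambda_jg_s.$$
With $u=a/\theta_1<1$ and $q=\theta_1/\theta_0$, we have $g_\pm=\theta_0[(1\mp u)^{-q}-1\mp qu]$. The binomial series shows that $g_-\le g_+$, and Lemma 5 gives $\lambda_jg_+\le G_j$. The table $f_j=\log\frac12(e^{f^+}+e^{f^-})$ is at least $f^s-\log2$ for both signs, so it satisfies (26).

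Within each class of equal masses, give every symbol the table with the smallest $G_j'$. Then (26) still holds. Put $\Phi=ak\varepsilon-\sum_jG_j'$ and $F_j=f_j-\Phi/n$.

In (1), take $u=1$ in the first term and $u=-\theta_0/\theta_1$ in the second. The first becomes $-\Phi$. By (26), the second is at most $(\theta_0\Phi-\Phi)/\theta_1=-\Phi$. Hence
$$-\Delta\ge\Phi\ge D-3t-m\log2\ge(1-3\eta)V-C.$$
Combine this with (25). Since $\Delta\le0$ and $(1+7\eta)/(1-3\eta)\le1+\gamma$, Theorem 2 follows. ∎
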